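\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\hs}{\mathrm{hs}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\sH}{\mathsf H}
\newcommand{\sG}{\mathsf G}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\sX}{\mathsf X}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sw}{\mathsf w}
\newcommand{\cA}{\mathcal A}
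\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\tn}[1]{{|\!|\!|#1|\!|\!|}}

\begin{document}
\title{The Thouless formula and parametric level statistics\\ for random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the bulk eigenvalues of a Gaussian block band matrix threaded by a magnetic flux move, on the scale of their spacing, like those of a mean-field Gaussian family. The model enters only through its conductance. This confirms a prediction of Simons and Altshuler, and it yields the Thouless relation between level curvature and conductance together with the full curvature distribution. The result holds in both symmetry classes and in all dimensions for blocks of size at least $N^{1/2+\epsilon}$. In one dimension this exponent is optimal.
\end{abstract}

{\scriptsize\noindent 2020 Mathematics Subject Classification: 60B20, 15B52, 82B44.\\
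Keywords and phrases: Thouless formula, level curvature, random band matrix, two-resolvent local law.\par}

\section{Introduction}

Let $H$ be an $N\times N$ Hermitian random matrix describing a disordered sample on a torus. Twist the boundary condition in one direction by a phase $e^{\ii\phi}$, or equivalently thread the torus by an Aharonov--Bohm flux. Denote the resulting matrix by $H(\phi)$ and its eigenvalues by $\lambda_j(\phi)$. Edwards and Thouless \cite{ET} proposed in 1972 that the response of a single level measures the dimensionless conductance $g$ of the sample:
\[
|\lambda_j''(0)|\sim g\Delta ,
\]
where $\Delta$ is the mean level spacing. This relation underlies the scaling theory of localization \cite{AALR}. We prove it in a sharp form for Gaussian block band matrices. For bulk eigenvalues, $\pi\lambda_j''(0)/(g\Delta)$ is asymptotically distributed according to
\begin{equation}\label{ZD}
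\mu_\beta(\dd\kappa)=\frac{C_\beta\,\dd\kappa}{(1+\kappa^2)^{1+\beta/2}},\qquad C_1=\frac12,\quad C_2=\frac2\pi ,
\end{equation}
where $\beta=1$ if $H$ is real and $\beta=2$ if it is complex. We deduce this from a stronger statement, predicted by Simons and Altshuler \cite{SA}. If energy is measured in units of $\Delta$ and flux in units of $g^{-1/2}$, then the joint motion of the levels has a limit that depends only on $\beta$.

Two bodies of work lead up to this problem. In physics, parametric level statistics have been studied through perturbation theory, the supersymmetric sigma model and numerics. In mathematics, the level statistics of a band matrix at \emph{zero} flux have recently been identified \cite{YY,ER,DYYY2,DYYY3}. The latter results do not determine the motion of the levels. The perturbation $\partial_\phi H$ is a function of $H$, so it brings no fresh randomness. Moreover, it would have no effect at all if the torus were cut open. We discuss earlier work in Section~\ref{sec:related}.

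Our approach comes from the mesoscopic central limit theorem for correlated matrices of Erd\H os and Lee \cite{EL}. They expand the expectation of a nonlinear function of traces in cumulants, treat the covariance as an operator, and estimate the resulting terms by a two-resolvent local law. The isolated small eigenvalue of the two-body stability operator gives the universal answer, and the remaining modes are negligible. We apply this scheme to the correlated pair $(H,\partial_\phi H)$. The modes of the stability operator are now plane waves. The constant mode sees $\partial_\phi H$ as an \emph{independent} mean-field Gaussian matrix, with variance proportional to $g$. The correlation between $H$ and $\partial_\phi H$ is carried entirely by the other modes.

Two new difficulties arise. First, the stability operator has no gap of order one, and we must work at the scale $\Delta$. We therefore need a two-resolvent bound with the correct dependence on the wave number (Proposition~\ref{prop:law}). We prove it by a flow argument in which a matrix martingale inequality replaces the usual hierarchy of longer resolvent chains. Second, all $N$ levels contribute to the curvature, through a sum that converges only conditionally. We handle this by a Wiener chaos expansion of the characteristic polynomial, which also constructs the limiting process.

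\subsection{Results}

Fix $d\ge1$, $\nu\in(0,1/(2d))$ and $\beta\in\{1,2\}$, and put $\chi=2/\beta-1$. Let $\Lambda=\mathbb Z_{L_1}\times\dots\times\mathbb Z_{L_d}$ with all $L_i\geq3$, and write $L=L_1$. Every site carries $n$ orbitals, so $N=n|\Lambda|$. We write $[i]\in\Lambda$ for the site of the index $i$.

\begin{assumption}[Block band matrix]\label{as:1}
Let $s(0)=1-2d\nu$, let $s(u)=\nu$ for the $2d$ neighbours $u$ of the origin, and let $s=0$ elsewhere. The Hermitian matrix $H$ is centered Gaussian with
\[
\E H_{ij}H_{kl}=n^{-1}s([j]-[i])\,(\delta_{il}\delta_{jk}+\chi\,\delta_{ik}\delta_{jl}).
\]
\end{assumption}

\begin{assumption}[Block size]\label{as:2}
For some fixed $\epsilon_0>0$ we have $|\Lambda|\le n^{1-\epsilon_0}$.
\end{assumption}

This is the Wegner orbital model. For $d=1$, $\nu=1/3$ and $\beta=2$ it is the model of \cite{YY}. Let $\alpha(\pm\mathbf e_1)=\pm1$ and $\alpha=0$ elsewhere, and set
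\[
H(\phi)_{ij}=e^{\ii\phi\,\alpha([j]-[i])/L}H_{ij}.
\]
The spectrum of $H$ is almost surely simple, so the $\lambda_j$ are analytic near $\phi=0$.

Let $m(z)$ be the Stieltjes transform of the semicircle law, and let $m(E)=m(E+\ii0)$. Fix $E\in(-2,2)$ and define
\begin{equation}\label{g}
\rho=\frac{\sqrt{4-E^2}}{2\pi},\qquad \Delta=\frac1{N\rho},\qquad g=\frac{2\pi D}{L^2\Delta}=\frac{\nu(4-E^2)N}{L^2}.
\end{equation}
Here $D=\nu\sqrt{4-E^2}$ is the diffusion constant. Indeed, the stability operator $1-|m(E+\ii\eta)|^2S$, where $S$ is convolution with $s$, has symbol approximately proportional to $2\eta+D|p|^2$ for small $\eta$ and $p$. Thus $g$ is the Drude conductance, given by the Einstein relation.

Let $M$ be an $N\times N$ GOE ($\beta=1$) or GUE ($\beta=2$) matrix with limiting spectrum $[-2,2]$. Let $\sV$ be a centered Gaussian Hermitian matrix with
\[
\E\sV_{ij}\sV_{kl}=\delta_{il}\delta_{jk}-\chi\,\delta_{ik}\delta_{jl}.
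\]
So $\sV$ is an unnormalized GUE matrix if $\beta=2$, and is imaginary and antisymmetric if $\beta=1$. We take $H$, $M$ and $\sV$ independent, and compare the families
\[
\mathcal H(\sigma)=\frac{H(\pi\sigma\sqrt{2/g}\,)-E}{\Delta},\qquad
\mathcal H_{\rm mf}(\sigma)=\frac N\pi M+\sigma\sV,\qquad\sigma\in\R .
\]
For a family $\mathcal G(\sigma)$ of Hermitian matrices, a \emph{statistic} is a finite vector
\begin{equation}\label{Z}
Z[\mathcal G]=\Big(\partial_\sigma^{\ell_a}\Tr\psi_a(\mathcal G(\sigma))\big|_{\sigma=\sigma_a}\Big)_{a},\qquad
\psi_a\in C_c^\infty(\R),\quad \sigma_a\in\R,\quad \ell_a\ge0 .
\end{equation}

\begin{theorem}[Parametric universality]\label{thm:1}
Under Assumptions \ref{as:1}--\ref{as:2}, for every fixed statistic, $Z[\mathcal H]$ and $Z[\mathcal H_{\rm mf}]$ converge in distribution to the same limit as $n\to\infty$.
\end{theorem}

The limit is described by the zeros of the random entire function \eqref{zeta}. For $\beta=1$ and fixed $\sigma$, the matrix $\mathcal H_{\rm mf}(\sigma)$ is the Pandey--Mehta ensemble \cite{PM}. Hence the theorem also shows that the flux drives the crossover from GOE to GUE statistics at $\phi\sim g^{-1/2}$.

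\begin{theorem}[Thouless formula]\label{thm:2}
Under Assumptions \ref{as:1}--\ref{as:2}, put
\[
\epsilon_j=\frac{\lambda_j(0)-E}\Delta,\qquad v_j=\frac{\pi\sqrt2\,\lambda_j'(0)}{\sqrt g\,\Delta},\qquad \kappa_j=\frac{\pi\lambda_j''(0)}{g\Delta}.
\]
For $\psi\in C_c(\R)$ and bounded continuous $\varphi:\R^2\to\R$,
\[
\lim_{n\to\infty}\E\sum_j\psi(\epsilon_j)\,\varphi(v_j,\kappa_j)=\E\varphi(v,\kappa)\int\psi(u)\,\dd u .
\]
Here $v$ and $\kappa$ are independent, $\kappa$ has law \eqref{ZD}, and $v$ is standard Gaussian if $\beta=2$ and zero if $\beta=1$.
\end{theorem}

\begin{remark}[Scope]
For $d=1$, Assumption \ref{as:2} says $g\gtrsim n^{\epsilon_0}$. Up to this small power it is the whole delocalized regime; see \cite{GR,FZ} for what happens at and beyond $g\sim1$. For $d\ge2$ the theorems should hold for much larger tori, and we do not reach those. We also do not treat non-Gaussian entries. Finally, $\int|\kappa|\,\dd\mu_1=1$, so Theorem \ref{thm:2} is the distributional form of the relation $g=\pi\langle|\lambda''|\rangle/\Delta$ for $\beta=1$. Convergence of this unbounded moment is not claimed.
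\end{remark}

\subsection{Related works}\label{sec:related}

Akkermans and Montambaux \cite{AM} related the conductance to the mean square level velocity. Simons and Altshuler \cite{SA} derived universal parametric correlations from the sigma model, and the flux-driven symmetry crossover was studied in \cite{DM,AIE}. The law \eqref{ZD} was conjectured by Zakrzewski and Delande \cite{ZD}. It was derived for mean-field Gaussian ensembles by von Oppen \cite{vO} and by Fyodorov and Sommers \cite{FS}. The Thouless relation was tested numerically for band matrices in \cite{CGIMZ} and for the Anderson model in \cite{BHMM}.

On the rigorous side, Bruneau, Jak\v si\'c, Last and Pillet \cite{BJLP} compared the Thouless and Landauer conductances of one-dimensional Jacobi matrices. Cipolloni, Erd\H os and Schr\"oder \cite{CES} studied gap statistics in one-parameter deformations of Wigner matrices. For band matrices, Yau and Yin \cite{YY} proved bulk universality in $d=1$ for block size $N^{1/2+\epsilon}$. Erd\H os and Riabov \cite{ER} extended this to general profiles and entry distributions, and \cite{DYYY2,DYYY3} treat complex Gaussian models in $d\geq2$. Ghosal and Remy \cite{GR} obtained the joint law of eigenvalues and eigenvector profiles at the one-dimensional threshold. These band matrix theorems concern zero flux. We know of no earlier proof of Theorem \ref{thm:1} or \ref{thm:2} for a model with spatial structure.

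Several ingredients of our proof have precedents. The flow in Section \ref{sec:law} goes back to \cite{vSW,DY,YY}, and subtracting the constant mode is a form of the sum-zero mechanism of \cite{YY}. For $d=1$, the local law and the bound on the lowest mode are known from \cite{YY,ER}. Noncommutative Khintchine inequalities were applied to random Schr\"odinger operators in \cite{BDH}. In Section \ref{sec:limit} we recover universality at zero flux by the comparison strategy of \cite{YY}, and we use a loop equation as in \cite{BMP}. At zero flux, \eqref{zeta} reduces to the stochastic zeta function of \cite{CNN,VV}.

\subsection{Organization}
Section \ref{sec:red} derives Theorem \ref{thm:1} from three propositions. After the preliminaries of Section \ref{sec:pre}, these are proved in Sections \ref{sec:law}--\ref{sec:limit}. Section \ref{sec:thouless} proves Theorem \ref{thm:2}.

\subsection{Notation}
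Functions on $\Lambda$ are identified with diagonal $N\times N$ matrices, and $P_x$ is the indicator of the site $x$. For $p$ in the dual torus $\Lambda^*$ let
\[
f_p(x)=e^{\ii p\cdot x},\qquad e_p=|\Lambda|^{-1/2}f_p,\qquad a_p=2\nu\sum_i(1-\cos p_i)\sim|p|^2 ,
\]
so that $Sf_p=(1-a_p)f_p$. The norms $\|\cdot\|_2$, $\|\cdot\|_\infty$ and the inner product $(\cdot,\cdot)$ of functions refer to counting measure. For matrices, $\|A\|$ is the operator norm, and
\[
\|A\|_\HS^2=\Tr AA^*,\qquad \|A\|_\hs^2=n^{-1}\Tr AA^*,\qquad \langle A\rangle_x=n^{-1}\Tr P_xA .
\]
For a function $c$ on $\Lambda$ we put $(c\circ H)_{ij}=c([j]-[i])H_{ij}$. We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $n$ and $\Lambda$. We write $X\prec Y$ if $\mathbb P(|X|>N^\xi Y)\le N^{-C}$ for all fixed $\xi,C>0$ and large $N$. Throughout,
\[
\varepsilon=(|\Lambda|/n)^{1/2}\le N^{-\epsilon_0/4}.
\]

\section{Proof of Theorem \ref{thm:1}}\label{sec:red}

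We pass to microscopic units by setting
\[
\sH=N(H-E),\qquad \sH(\theta)=N\big(H(L\theta/\sqrt{2\nu N})-E\big),\qquad \sH_\sX(\theta)=\sH+\theta\sX-\tfrac12\theta^2E .
\]
By \eqref{g}, $\mathcal H(\sigma)=\rho\,\sH(\sigma/\rho)$. The basic estimate is the following.

\begin{proposition}[Two-resolvent bound]\label{prop:law}
Let $G=(H-z)^{-1}$ and fix $\xi>0$. Uniformly in $|\Re z|\le2-\xi$, $N^{-1+\xi}\le\Im z\le10$ and $p\neq0$,
\begin{gather}
|N^{-1}\Tr G-m(z)|\prec\frac1{n\sqrt{\Im z}}+\frac1{N\Im z},\label{La}\\
N^{-1}\Tr\big(|G|f_p|G|\bar f_p\big)\prec\frac1{a_p},\qquad |N^{-1}\Tr Gf_p|\prec\frac1{\sqrt{Na_p}}.\label{Lb}
\end{gather}
\end{proposition}

It allows us to replace the flux by an independent perturbation.

\begin{proposition}[Comparison]\label{prop:comp}
For every statistic $Z$ and every bounded smooth function $F$ with bounded derivatives, $\E F(Z[\sH(\cdot)])-\E F(Z[\sH_\sV])\to0$.
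\end{proposition}

\begin{proposition}[Limit for an independent perturbation]\label{prop:limit}
Every statistic of the family $\sigma\mapsto\rho\,\sH_\sV(\sigma/\rho)$ converges in distribution. The limit depends on the model and on $E$ only through $\beta$. It is unchanged if $H$ is replaced by $M$.
\end{proposition}

By Propositions \ref{prop:comp} and \ref{prop:limit}, $Z[\mathcal H]$ converges to this limit. If $H$ is replaced by $M$ and $E=0$, the family in Proposition \ref{prop:limit} is $\mathcal H_{\rm mf}$. This proves Theorem \ref{thm:1}. \qed

\section{Preliminaries}\label{sec:pre}

\begin{lemma}\label{lem:sums}
We have $a_p\gtrsim|\Lambda|^{-2}$ for $p\ne0$. For $\eta\in(0,1]$,
\[
\sum_{p\ne0}a_p^{-1/2}\prec|\Lambda|,\qquad \sum_{p\ne0}a_p^{-1}\lesssim|\Lambda|^2,\qquad \sum_{p\neq0}(a_p+\eta)^{-1}\lesssim|\Lambda|\eta^{-1/2}.
\]
\end{lemma}
\begin{proof}
If $0<a_p\le u$, some coordinate $p_i$ is nonzero and of size $O(\sqrt u)$. There are $O(|\Lambda|\sqrt u)$ such $p$. Hence the $j$-th smallest nonzero $a_p$ is at least $c(j/|\Lambda|)^2$.
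\end{proof}

The next inequality is standard; see \cite{BGM}. We also apply it to vectors and scalars.

\begin{lemma}\label{lem:mart}
Let $\mathcal M_t=\sum_\gamma\int_0^tA_\gamma\,\dd B_\gamma$, where the $B_\gamma$ are independent real Brownian motions and the $A_\gamma$ are adapted matrices of size at most $N$. Suppose that
\[
\int_0^t\Big(\Big\|\sum_\gamma A_\gamma A_\gamma^*\Big\|+\Big\|\sum_\gamma A_\gamma^*A_\gamma\Big\|\Big)\dd s\le v
\]
for a deterministic $v$. Then $\sup_{s\le t}\|\mathcal M_s\|\prec\sqrt v$.
\end{lemma}
\begin{proof}
By dilation we may assume that the $A_\gamma$ are Hermitian. The second derivative of $\Tr e^{X}$ in a direction $A$ is at most $\Tr e^XA^2$. Hence $\exp(-\frac{u^2}2\int_0^t\|\sum A_\gamma^2\|\dd s)\Tr e^{u\mathcal M_t}$ is a supermartingale for real $u$. Take $u=\pm v^{-1/2}$ and use the maximal inequality.
\end{proof}

Apart from classical facts about Gaussian matrices and the sine processes, we use one external result. It is the following special case of \cite[Theorem 2.2]{LSY}, in both symmetry classes.

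\begin{theorem}[Landon--Sosoe--Yau]\label{thm:LSY}
Fix a small $\xi>0$ and let $t\sim N^{-1+2\xi}$. Let $V$ be a deterministic matrix in the symmetry class of $M$ with $\|V\|\lesssim1$. Suppose that $N^{-1}\Im\Tr(V-z)^{-1}\sim1$ for $|\Re z-E|\le c$ and $N^{-1+\xi}\le\Im z\le10$. Rescale the spectrum of $V+\sqrt tM$ around $E$ by $N$ times the density at $E$ of the corresponding free convolution. Then its correlation functions converge weakly to those of the $\mathrm{Sine}_\beta$ process of unit density.
\end{theorem}

\section{Proof of Proposition \ref{prop:law}}\label{sec:law}

\subsection{The flow}
Write $m(z)=\sqrt{t_*}\,m_0$ with $|m_0|=1$. Then $\Im m_0\sim1$, $t_*\sim1$ and $1-t_*\sim\Im z$. Let $H_t$ be the matrix Brownian motion with $H_0=0$ whose law at time one is that of $H$. Its It\^o rule is
\[
\dd H\,A\,\dd H=(S\langle A\rangle+\chi\cJ[A])\,\dd t,\qquad \cJ[A]_{ij}=n^{-1}s([j]-[i])A_{ji}.
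\]
For $t\le t_*$ put
\[
\eta=1-t,\qquad R=\eta^{-1/2}+(|\Lambda|\eta)^{-1},\qquad\Psi=R/n .
\]
Both $R$ and $\Psi\sqrt\eta$ are increasing in $t$. For some $c=c(\xi,\epsilon_0)>0$, which may decrease from line to line,
\begin{equation}\label{small}
\Psi+\Psi|\Lambda|\sqrt\eta\le N^{-c},\qquad \Psi\sqrt\eta\lesssim N^{-1/2}.
\end{equation}

Let $\mathfrak M$ consist of the numbers $rm_0$ and $r\bar m_0$, where $r=1$ or $r=1-2^{-j}$ with $1\le j\le\log_2N$. For $m_i\in\mathfrak M$ let
\[
z_i=-1/m_i-tm_i,\qquad G_i=(H_t-z_i)^{-1},\qquad \Gamma_i=\langle G_i\rangle-m_i .
\]
In this section $G$ is the resolvent belonging to $m_0$, and $\sw=|G|^{1/2}$. At time $t_*$ it has the law of $t_*^{-1/2}(H-z)^{-1}$. We have $|\Im z_i|\sim\eta+1-r$, and $|z_i-z_0|\lesssim\eta+1-r$. Therefore, as long as $\|H_t\|\lesssim1$,
\begin{equation}\label{dyadic}
|G_i|\lesssim|G|\lesssim\sum_{m_j\in\mathfrak M:\ \Im m_j>0}\Im G_j .
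\end{equation}
In particular $G_i=\sw U\sw$ for a bounded function $U$ of $H_t$. It\^o's formula gives
\begin{equation}\label{dG}
\dd G_i=-G_i\,\dd H\,G_i+G_iD_iG_i\,\dd t,\qquad D_i=S\Gamma_i+\chi\cJ[G_i].
\end{equation}

For any pair $m_1,m_2\in\mathfrak M$ define operators on $\ell^2(\Lambda)$ by
\[
Tf=\langle G_1fG_2\rangle,\qquad \cA=(m_1m_2)^{-1}-tS,\qquad\Theta=\cA^{-1},\qquad\cE=T-\Theta .
\]
Here $\cA$ is the two-body stability operator, and $\cE=0$ at $t=0$. Transposing $T$ exchanges the two members of the pair. With $Y=G_1fG_2$ we have $\dd(Tf)=TSTf\,\dd t+\dd\cF[f]$, where
\begin{equation}\label{F}
\dd\cF[f]=-\langle G_1\dd H\,Y+Y\dd H\,G_2\rangle+\langle G_1D_1Y+YD_2G_2+\chi G_1\cJ[Y]G_2\rangle\,\dd t .
\end{equation}
The eigenvalues $\cA(p)$ of $\cA$ satisfy $|\cA(p)|\ge1-t|1-a_p|\gtrsim a_p+\eta$. Since $\cA_s=\cA_t+(t-s)S$,
\begin{equation}\label{prop}
\|\Theta_t\cA_s\|_{2\to2}\le\eta_s/\eta_t\qquad(s\le t).
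\end{equation}
If $m_1,m_2$ lie in the same half-plane, the argument of $m_1m_2$ stays away from zero. As $s(0)>0$, the matrix $\cA$ is then uniformly diagonally dominant, so $\|\Theta\|_{\infty\to\infty}\lesssim1$. If they lie in opposite half-planes, the resolvent identity gives
\begin{equation}\label{Ward}
\cA(0)G_1G_2=\frac{G_1-G_2}{m_1-m_2},\qquad \omega\coloneqq(T\cA-1)1=\frac{\Gamma_1-\Gamma_2}{m_1-m_2},
\end{equation}
where $|m_1-m_2|\gtrsim1$.

\subsection{The stopping time}
Let $\mathfrak F=\{e_p\}\cup\{P_x\}$, and put $q(e_p)=(a_p+\eta)^{-1}$ and $q(P_x)=R$. Fix a large constant $C_*$, and then let $K$ be an arbitrarily small positive power of $N$. Let $\tau\le t_*$ be the first time at which $\|H_t\|$ reaches a large constant, or one of the following fails for some $x$, $p$, $f\in\mathfrak F$, or members of $\mathfrak M$:
\begin{align}
\|\cE e_p\|_2&\le K^{C_*}\Psi\sqrt{q(e_p)/\eta},\tag{S1}\\
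\|[G,e_p]\|_\hs^2&\le Ka_p/\eta^2,\tag{S2}\\
\|\sw f\sw\|_\hs^2&\le Kq(f),\tag{S3}\\
\|\sw P_x\sw\|&\le K^2R,\tag{S4}\\
\|\Gamma_i\|_\infty&\le K^3\Psi.\tag{S5}
\end{align}
The bound on $\|H_t\|$ holds for all $t\le1$ with overwhelming probability, by the Gaussian norm bound for each block. We shall improve each of (S1)--(S5) on $[0,\tau]$. All estimates below are for $t\le\tau$, and the exponents $C$ do not depend on $C_*$. Martingales are stopped at $\tau$. Lemma \ref{lem:mart} is applied for final times in a grid of mesh $N^{-10}$, which makes the bounds simultaneous in $t$.

We first collect some consequences of the definition. Put $\|A\|_s^2=\sum_{y,z}s(y-z)\|P_yAP_z\|_\hs^2$. The quadratic variation of $n^{-1}\Tr(A\,\dd H)$ has rate $O(n^{-2}\|A\|_s^2)$. Also,
\begin{equation}\label{J}
|n^{-1}\Tr A\cJ[B]|\le n^{-1}\|A\|_s\|B\|_s,\qquad\|\cJ[A]\|\lesssim n^{-1}\max_{y,z}\|P_yAP_z\| .
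\end{equation}
The Ward identity, (S4) and (S5) give
\begin{equation}\label{basic}
\begin{gathered}
\|P_xG_i\|_\hs^2\lesssim|\Im z_i|^{-1},\qquad \|P_xG_iP_y\|\lesssim K^2R,\qquad\|D_i\|\lesssim K^3\Psi,\\
\|A\sw\|_s^2+\|\sw A\|_s^2\lesssim K^2R\,\|A\|_\hs^2\quad\text{for every }A.
\end{gathered}
\end{equation}
Expanding $P_x$ in plane waves and using (S1) and Lemma \ref{lem:sums}, we get
\[
\|\cE P_x\|_2\prec K^{C_*}\Psi\eta^{-1/2}\big(|\Lambda|^{1/2}+(|\Lambda|\eta)^{-1/2}\big).
\]
The norms of $\cE$ on $\ell^2$ and of its transpose on $\ell^\infty$ are at most $|\Lambda|^{1/2}\max_x\|\cE P_x\|_2$. Moreover $\Psi^2|\Lambda|/R=\Psi\varepsilon^2$. So \eqref{small} and Lemma \ref{lem:sums} yield
\begin{equation}\label{Tbound}
\|\cE\|_{2\to2}+\|\cE\|_{\infty\to\infty}\le N^{-c}/\eta,\qquad \|Tf\|_2\lesssim\sqrt{q(f)/\eta}\quad(f\in\mathfrak F).
\end{equation}

\subsection{The error terms}
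We say that a vector-valued differential $\mathbf b\,\dd t+\dd\mathcal M$ has \emph{size} $y$ if
\[
\|\mathbf b\|_2\le K^C\Psi\eta^{-1/2}y,\qquad\sum_x\dd[\mathcal M_x,\overline{\mathcal M_x}]\le K^C\Psi^2y^2\,\dd t .
\]

\begin{lemma}\label{lem:size}
Let $f=e_p$. Then $\dd\cF[f]$ has size $\sqrt{q(f)}/\eta$. For a pair in opposite half-planes, both $\cA(0)(\dd\cF[f]-f\,\dd\cF[1])$ and $[TS,f]\,\omega\,\dd t$ have size $\sqrt{a_p}/\eta$.
\end{lemma}
\begin{proof}
Consider the terms of \eqref{F} at the site $x$, leaving aside the last one. By \eqref{basic},
\[
n^{-2}\|YP_xG_1\|_s^2\lesssim K^4\Psi^2\|YP_x\|_\hs^2,\qquad|\langle G_1D_1Y\rangle_x|\lesssim K^3\Psi\eta^{-1/2}\|YP_x\|_\hs .
\]
The mirror terms obey the same bounds with $P_xY$. Summing squares over $x$, these terms have size $\|Y\|_\hs\lesssim\sqrt{Kq(f)}/\eta$.

In $\cA(0)(\dd\cF[f]-f\,\dd\cF[1])$, the matrix $Y$ is replaced at the site $x$ by $Y^x=\cA(0)G_1(f-f(x))G_2$. We have
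\[
Y^xP_x=\cA(0)G_1[f,G_2]P_x,\qquad P_xY^x=P_x\cA(0)[G_1,f]G_2 .
\]
The matrices $U_i=G_iG^{-1}$ are bounded, and $[f,G_i]=U_i[f,G]U_i$. By \eqref{Ward}, the matrix $\cA(0)G_1U_2=\cA(0)U_1G_2$ is bounded too. So these terms have size $\|[G,f]\|_\hs$, which is controlled by (S2).

We test the last term of \eqref{F} against a function $h$ with $\|h\|_2=1$. This gives $n^{-1}\Tr G_2hG_1\cJ[Y]$. With $\eta'=\max_i|\Im z_i|$, \eqref{basic} implies
\[
\|G_2hG_1\|_s^2\lesssim\frac{K^2R}{\eta\eta'},\qquad\|Y\|_s^2\lesssim\frac{K^3Rq(f)}\eta .
\]
Now \eqref{J} completes the first claim. For the second, use $G_1fG_2=fG_1G_2+[G_1,f]G_2$ and $\cJ[fB]=\cJ[B]f$. The tested term becomes
\[
n^{-1}\Tr\big([f,G_2]hG_1\,\cJ[\cA(0)G_1G_2]\big)+n^{-1}\Tr\big(G_2hG_1\,\cJ[\cA(0)[G_1,f]G_2]\big).
\]
The first trace is $O(K^2\Psi\eta^{-1/2}\|[G,f]\|_\hs)$, by \eqref{Ward}, \eqref{J} and \eqref{basic}. Since $|\cA(0)|\lesssim\eta'$, we have $|\cA(0)U_1G_2|^2\lesssim\eta'|G|$. Hence $\|\cA(0)[G_1,f]G_2\|_s^2\lesssim K^2R\eta'\|[G,f]\|_\hs^2$, and the second trace obeys the same bound as the first.

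Finally,
\[
[TS,f]\,\omega=\langle[G_1,f](S\omega)G_2\rangle+T[S,f]\,\omega .
\]
Its $\ell^2$ norm is at most $C\|\omega\|_\infty(\eta^{-1/2}\|[G,f]\|_\hs+\eta^{-1}\sqrt{a_p})$, and $\|\omega\|_\infty\lesssim K^3\Psi$.
\end{proof}

\subsection{Closing the estimates}

\emph{Improvement of} (S1). For a pair in opposite half-planes let $u=(T\cA-1)e_p-e_p\omega$. Then $u=0$ at $t=0$. Since $\cA(p)=\cA(0)+ta_p$, we have $\dd u=TSu\,\dd t+\dd\mathcal N$ with
\[
\dd\mathcal N=[TS,e_p]\,\omega\,\dd t+ta_p\,\dd\cF[e_p]+\cA(0)\big(\dd\cF[e_p]-e_p\,\dd\cF[1]\big).
\]
By Lemma \ref{lem:size}, $\dd\mathcal N$ has size $\sqrt{a_p}/\eta$. Duhamel's formula reads
\[
u_t=\Theta_t\int_0^t\cA_s\,(\cE_sSu_s\,\dd s+\dd\mathcal N_s).
\]
Use \eqref{prop}, Lemma \ref{lem:mart}, and $\Psi_s\sqrt{\eta_s}\le\Psi_t\sqrt{\eta_t}$. The $\mathcal N$-term is then $\prec K^C\Psi_t\sqrt{a_p/\eta_t}$. The other term is at most $N^{-c}\eta_t^{-1}\int_0^t\|u_s\|_2\,\dd s$ by \eqref{Tbound}. It is absorbed after taking the supremum of $\|u_t\|_2\sqrt{\eta_t}/\Psi_t$. Thus
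\begin{equation}\label{u}
\|u\|_2\prec K^C\Psi\sqrt{a_p/\eta}.
\end{equation}
As $\cE e_p=(u+e_p\omega)/\cA(p)$, we obtain $\|\cE e_p\|_2\prec K^C\Psi\sqrt{q(e_p)/\eta}$.

For a pair in the same half-plane take $u=(T\cA-1)e_p$ and $\dd\mathcal N=\cA(p)\,\dd\cF[e_p]$. The same argument gives the same bound on $\cE e_p$, because $|\cA(p)|\sim1$. This improves (S1) if $C_*>C$.

\emph{Improvement of} (S2). For the pair $(G,G^*)$ we have $\cA(p)=\eta+ta_p$ and
\[
\|[G,e_p]\|_\hs^2=2\Re\,(e_p,\,e_pT1-Te_p)\lesssim a_p/\eta^2+\|u\|_2/\eta .
\]
For $p\neq0$, \eqref{u} bounds the ratio of the second term to the first by $K^C\Psi\sqrt{\eta/a_p}$. This is small by Lemma \ref{lem:sums} and \eqref{small}.

\emph{Improvement of} (S3). For $f\in\mathfrak F$ we integrate the equation for $(f,Tf)=n^{-1}\Tr\bar fG_1fG_2$. The term $(f,TSTf)$ is $O(q(f)/\eta)$ by \eqref{Tbound}. In $(f,\dd\cF[f])$, the terms containing $D_i$ are at most $C\|\sw D_i\sw\|\,\|\sw f\sw\|_\hs^2$. The term containing $\cJ[Y]$ is at most $n^{-1}\|G_2\bar fG_1\|_s\|Y\|_s$. Both bounds are $O(K^C\Psi q(f)/\eta)$. The quadratic variation has rate bounded by
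\[
n^{-2}\|G_1fG_2\bar fG_1\|_s^2\lesssim n^{-2}\frac{K^2R}\eta\,n\|\sw f\sw\|_\hs^4\le\frac{K^4\Psi q(f)^2}\eta
\]
and its mirror image. Since $q(f)$ increases in time, $|(f,Tf)|\prec q(f)$ for every pair. By \eqref{dyadic}, $\|\sw f\sw\|_\hs^2\prec q(f)$.

\emph{Improvement of} (S4). Apply Lemma \ref{lem:mart} to the matrix $P_xG_iP_x$. For $A\geq0$ we have $\dd H\,A\,\dd H\le2S\langle A\rangle\,\dd t$. In the real case this follows by writing $H=(X+X^{\mathsf T})/\sqrt2$, where $X$ has independent entries. By (S3),
\[
\|P_yG_iP_x\|_\hs^2\lesssim\|\sw P_x\sw\|_\hs\|\sw P_y\sw\|_\hs\le KR .
\]
So the integrand in Lemma \ref{lem:mart} is $O(KR\,\|P_xG_i\|^2)=O(K^3R^2/\eta)$. The drift in \eqref{dG} contributes $O(K^5\Psi R/\eta)$ per unit time. Hence $\|P_xG_iP_x\|\prec K^{3/2}R$. By \eqref{dyadic}, the same bound holds for $\|\sw P_x\sw\|=\|P_x|G|P_x\|$.

\emph{Improvement of} (S5). With $T$ belonging to the pair $(G_i,G_i)$,
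\begin{equation}\label{dGamma}
\dd\Gamma_i=TS\Gamma_i\,\dd t+\chi\langle G_i\cJ[G_i]G_i\rangle\,\dd t-\langle G_i\,\dd H\,G_i\rangle .
\end{equation}
At each site the second term is $O(K^2\Psi/\eta)$, and the quadratic variation has rate $O(K^4\Psi^2/\eta)$. Moreover $\|T\|_{\infty\to\infty}\le C+N^{-c}/\eta$ has a bounded time integral. Gr\"onwall's inequality gives $\|\Gamma_i\|_\infty\prec K^2\Psi$.

By continuity, $\tau=t_*$ with overwhelming probability. Since the exponent of $K$ is arbitrary, (S5) and (S3) prove \eqref{La} and the first bound in \eqref{Lb}.

For the second bound, test \eqref{dGamma} against $e_p$. By \eqref{Tbound}, \eqref{J} and $\|G\|_s^2\lesssim K|\Lambda|R$, both drift terms are $O(K^C\Psi\sqrt{|\Lambda|/(a_p\eta)})$. The quadratic variation has rate $O(K^CR/(n^2a_p\eta))$, which is $O(K^C\Psi^2|\Lambda|/a_p)$ because $R\eta|\Lambda|\geq1$. After integration, $|\Lambda|^{-1/2}|(e_p,\langle G\rangle)|\prec\Psi\sqrt{\eta/a_p}$, and \eqref{small} concludes the proof. \qed

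\section{Proof of Proposition \ref{prop:comp}}\label{sec:comp}

\subsection{Contractions}
Let $\sG(w)=(\sH-w)^{-1}$ and $\sW=|\sH-\ii|^{-1/2}$. Define
\[
\tn A=\|\sW^{-1}A\sW^{-1}\|+\max_{p\neq0}\sqrt{Na_p}\,|\Tr f_pA| .
\]
For $\beta=1$ this norm is invariant under transposition. Proposition \ref{prop:law} implies
\begin{equation}\label{micro}
\Tr\sW^2\prec1,\qquad\|\sW f_p\sW\|_\HS^2\prec\frac1{Na_p}\quad(p\neq0),\qquad\tn{\sG(\pm\ii y)}\prec1\quad(1\le y\le N).
\end{equation}
Indeed, the first two bounds follow from $\sW^2\le N^\xi|\sG(\ii N^\xi)|$, with a dyadic decomposition for the first. They give $\tn A\prec\|\sW^{-1}A\sW^{-1}\|_\HS$, and hence
\begin{equation}\label{chain}
\tn{AXB}\prec\tn A\,\|\sW X\sW\|_\HS\,\tn B,\qquad\|\sW X\sW\|_\HS\prec\|X\| .
\end{equation}
The third bound in \eqref{micro} is \eqref{Lb} for $y\ge N^\xi$. It extends to smaller $y$ by \eqref{chain} and the resolvent identity.

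For dyadic $y\geq1$ let $\Omega_y=\sum_{y\le2^j\le N}\Im\sG(\ii2^j)$. On the event $\|H\|\lesssim1$ we have $\Omega_y\sim|\sH-\ii y|^{-1}$. Unlike $\sW^2$, this matrix is easy to differentiate.

All pairs of Gaussian matrices below have covariances of the form
\[
\E\sX_{ij}\sX'_{kl}=\sum_pf_p([i])\bar f_p([j])\,\big(k_p\,\delta_{il}\delta_{jk}+\chi k'_p\,\delta_{ik}\delta_{jl}\big).
\]
We call $k$ and $k'$ the \emph{symbols} of the pair. Gaussian integration by parts produces \emph{contractions}. These are the expectations of $\Tr\sX A\sX'B$ or of $\Tr\sX A\,\Tr\sX'B$ with $A$ and $B$ held fixed.

\begin{lemma}\label{lem:contr}
Let $\mathfrak n=\tn A\,\tn B$.
\begin{enumerate}
\item[(i)] If the symbols are bounded, the mode $p=0$ contributes $O_\prec(\mathfrak n)$ to a contraction. All other modes together contribute $O_\prec(\varepsilon^2\mathfrak n)$.
\item[(ii)] If $|k_p|+|k_p'|\lesssim\sqrt{Na_p}$, the contraction is $O_\prec(\varepsilon\mathfrak n)$.
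\end{enumerate}
\end{lemma}
\begin{proof}
The mode $p$ contributes a symbol times $\Tr f_pB\,\Tr\bar f_pA$ or $\Tr f_pB\bar f_pA$, possibly with $B$ transposed. By \eqref{micro} these traces are $O_\prec(\mathfrak n)$ for $p=0$, and $O_\prec(\mathfrak n/(Na_p))$ otherwise. Now sum using Lemma \ref{lem:sums} and $|\Lambda|^2/N=\varepsilon^2$.
\end{proof}

Call a function $c$ on $\Lambda$ \emph{centered} if it is bounded, $c(-u)=\overline{c(u)}$, and $\sum_us(u)c(u)=0$. For $\sX=\sqrt N\,c\circ H$ with $c$ centered, the pair $(\sX,\sX)$ has bounded symbols. The symbols of $(\sX,\sH)$ are $\sqrt N$ times the Fourier transform of $sc$, which vanishes at $p=0$. So they satisfy (ii). The main example is
\[
\sJ=\partial_\theta\sH(0)=\sqrt{N/(2\nu)}\;\ii\alpha\circ H .
\]
Since $\sum_u s(u)\alpha(u)^2=2\nu$, the symbols of $(\sJ,\sJ)$ at $p=0$ are $k_0=1$ and $k_0'=-1$. These are also the symbols of $(\sV,\sV)$, which has no other modes. This identity is the source of the constant in \eqref{g}. Likewise, if $H'$ is an independent copy of $H$, then $\sqrt NH'$ and $\sqrt NM$ have the same symbols at $p=0$.

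\begin{lemma}\label{lem:X}
Let $\sX$ be $\sqrt N\,c\circ H$ with $c$ centered, or one of $\sqrt NH'$, $\sqrt NM$, $\sV$. Then $\|\sW\sX\sW\|_\HS\prec1$.
\end{lemma}
\begin{proof}
Let $\Omega=\Omega_1$ and $Q=\Tr\sX\Omega\sX\Omega\sim\|\sW\sX\sW\|_\HS^2$. In $\E Q^k$, integrate by parts in the first $\sX$ of one factor. There are four kinds of terms, which we bound by Lemma \ref{lem:contr} and \eqref{chain}.
\begin{itemize}
\item Contraction with the second $\sX$ of that factor gives $O_\prec(Q^{k-1})$.
\item Contraction with an $\sX$ in another factor has $A=B=\Omega\sX\Omega$, and gives $O_\prec(Q^{k-1})$.
\item Contraction with $\sH$ in the same factor involves the matrices $\sG$ and $\sG\sX\Omega$, and gives $O_\prec(\varepsilon Q^{k-1/2})$.
\item Contraction with $\sH$ in another factor involves $\Omega\sX\Omega$ and $\sG\sX\Omega\sX\sG$, and gives $O_\prec(\varepsilon Q^{k-1/2})$.
\end{itemize}
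The last two kinds are absent if $\sX$ is independent of $H$. Thus $\E Q^k\le N^\xi\,\E(Q^{k-1}+Q^{k-1/2})+1$ for all fixed $\xi$ and $k$. H\"older's inequality gives $Q\prec1$.
\end{proof}

\subsection{Interpolation}

\begin{lemma}\label{lem:interp}
Let $(\sX,\sX^\circ)$ be $(\sJ,\sV)$ or $(\sqrt NH',\sqrt NM)$, and let $F$ be as in Proposition \ref{prop:comp}. There is $\xi>0$, depending only on $\epsilon_0$ and the orders $\ell_a$, such that
\[
\E F(Z[\sH_\sX])-\E F(Z[\sH_{\sX^\circ}])\to0 .
\]
The convergence is uniform for evaluation points $|\theta_a|\le N^\xi$ and for $\psi_a$ in a bounded subset of $C_c^\infty(\R)$.
\end{lemma}
\begin{proof}
Take a dyadic $y\sim N^{10\xi}$ and a smooth $\vartheta$ with $\mathbf 1_{[-1,1]}\le\vartheta\le\mathbf 1_{[-2,2]}$. Set
\[
\sX_u=\sqrt u\,\sX+\sqrt{1-u}\,\sX^\circ,\qquad Q_u=\Tr(\Omega_y\sX_u)^4,\qquad\Phi_u=F(Z[\sH_{\sX_u}])\,\vartheta(\sqrt y\,Q_u).
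\]
On the support of the cutoff, $\|\theta\,\Omega_y^{1/2}\sX_u\Omega_y^{1/2}\|\lesssim N^\xi y^{-1/8}\to0$. A Neumann series then shows that $\widetilde\sG=(\sH+\theta\sX_u-\ii y)^{-1}$ satisfies $\|\sW^{-1}\widetilde\sG\sW^{-1}\|\lesssim1$. By the resolvent identity and Lemma \ref{lem:X}, $\tn{\widetilde\sG}\prec N^\xi$.

For bounded $w$ write $\widehat\sG=(\sH_{\sX_u}(\theta)-w)^{-1}$ and $b=w+\frac12\theta^2E-\ii y$. Then $\widehat\sG=\widetilde\sG+b\widetilde\sG^2+b^2\widetilde\sG\widehat\sG\widetilde\sG$ and $\|\widehat\sG\|\le|\Im w|^{-1}$. Therefore
\begin{equation}\label{pert}
\tn{\widehat\sG}\prec y^C/|\Im w| .
\end{equation}

We represent $\Tr\psi_a$ by the Helffer--Sj\"ostrand formula, using an extension whose $\bar\partial$-derivative vanishes to infinite order on $\R$. The first two derivatives of $Z$ and $Q_u$ with respect to the matrices become integrals of traces of products of bounded length. In these products, resolvents alternate with $\sX_u$, with scalars, or with the directions of differentiation. By \eqref{chain} and \eqref{pert}, every segment between two directions has norm $\tn\cdot\prec(y/|\Im w|)^C$, where $w$ is the spectral parameter of that trace. The powers of $|\Im w|^{-1}$ are absorbed by the extension.

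Integration by parts in $\partial_u\E\Phi_u$ gives two terms. The first is half the second derivative in $\sX_u$, contracted with the difference of the covariances of $\sX$ and $\sX^\circ$. Its zero mode cancels, so it is $O_\prec(\varepsilon^2y^C)$ by Lemma \ref{lem:contr}(i). The second is $1/(2\sqrt u)$ times the mixed derivative, contracted with the covariance of $\sX$ and $\sH$. It is $O_\prec(u^{-1/2}\varepsilon y^C)$ by Lemma \ref{lem:contr}(ii). Exceptional events are negligible, because all terms have polynomially bounded moments. Hence $\E\Phi_1-\E\Phi_0\to0$ if $\xi$ is small.

It remains to remove the cutoff. By Wick's formula, $\E[Q_0\,|\,H]\lesssim\|\Omega_y\|(\Tr\Omega_y)^3\prec1/y$. So the cutoff equals one with probability tending to one at $u=0$. The case $F=1$ of what we have proved shows that it tends to one in probability at $u=1$ as well.
\end{proof}

To prove Proposition \ref{prop:comp}, we replace $\sH(\theta)$ by $\sH_\sJ(\theta)$. The function $c=\alpha^2/(2\nu)-1$ is centered. Taylor expansion of the phase gives, for bounded $\theta$,
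\[
\mathsf R(\theta)\coloneqq\sH(\theta)-\sH_\sJ(\theta)=-\tfrac12\theta^2\,(H-E+c\circ H)+O_\prec(N^{-1/2}).
\]
The error is in operator norm, and the expansion may be differentiated in $\theta$. We have $\|\sW(H-E)\sW\|\le1/N$. So Lemma \ref{lem:X} and \eqref{chain} give $\|\sW\,\partial_\theta^\ell\mathsf R\,\sW\|_\HS\prec N^{-1/2}$.

On the event $\sqrt y\,Q_1\le2$, the proof of \eqref{pert} thus applies to $\sH_\sJ+u\mathsf R$ for all $u\in[0,1]$. This event has probability tending to one. Differentiating in $u$ shows that $Z[\sH(\cdot)]-Z[\sH_\sJ]\to0$ in probability. Lemma \ref{lem:interp} finishes the proof. \qed

\section{Proof of Proposition \ref{prop:limit}}\label{sec:limit}

\subsection{The spectrum at zero flux}
Let $(x_j)$ be the eigenvalues of $\sH$, labelled by $j\in\mathbb Z$ in increasing order with $x_{-1}<0<x_0$. Put $r_j=1/x_j$, with $r_j=0$ for absent labels, and $b=\sum_jr_j$.

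\begin{lemma}\label{lem:zero}
The pair $(r,b)$ converges in distribution in $\ell^2\times\R$. In the limit, $(x_j)$ is the $\mathrm{Sine}_\beta$ process of density $\rho$, and $b=-E/2+\mathrm{p.v.}\sum_jr_j$. The number of $x_j$ in a bounded interval has bounded second moment. The same statements hold with $M$ in place of $H$.
\end{lemma}
\begin{proof}
Let $t=N^{-1+2\xi}$. The matrix $(H+\sqrt tH')/\sqrt{1+t}$ has the law of $H$. In microscopic units it is the image of $\sH_{\sqrt NH'}(N^\xi)$ under an affine map that tends to the identity. By Lemma \ref{lem:interp}, its point process has the same limit as that of $(H+\sqrt tM)/\sqrt{1+t}$.

By \eqref{La}, Theorem \ref{thm:LSY} applies conditionally on $H$. The same estimate, inserted in the subordination equation, shows that the density of the free convolution at $E$ tends to $\rho$. The sine process is determined by its correlation functions. Hence $(x_j)$ converges to it in distribution. For $M$ this is classical.

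To control distant levels, fix $y\ge1$. Let $z=E+\ii y/N$, $\sG=\sG(\ii y)$, $\mathfrak m=\Tr\sG$ and $P=1+z\mathfrak m+\mathfrak m^2$. We have $1+z\mathfrak m=\Tr H\sG$. The pair $(H,\sH)$ has bounded symbols, equal to one at $p=0$. Integration by parts and Lemma \ref{lem:contr}(i) give
\[
\E|P|^2=-\chi\,\E\big[\bar P\,\Tr\sG^2\big]-\tfrac2\beta\,\E\big[(\bar z+2\bar{\mathfrak m})\Tr\sG\sG^{*2}\big]+o(1).
\]
For $M$ this holds without the error term. We have $|\Tr\sG^2|\le|\mathfrak m|/y$, $|\Tr\sG\sG^{*2}|\le|\mathfrak m|/y^2$ and $|\mathfrak m|^2\lesssim1+|P|$. Hence $\limsup\E|P|^2\lesssim y^{-2}$. Since $P=(\mathfrak m-m(z))(\mathfrak m-1/m(z))$ and $\Im\mathfrak m>0$,
\begin{equation}\label{far}
\limsup_{N\to\infty}\E|\mathfrak m-m(E)|^2\lesssim y^{-2}.
\end{equation}

The case $y=1$ gives the bound on the number of levels. Next, $\sum_{|x_j|>y}r_j^2\le2\Im\mathfrak m/y$, which gives convergence in $\ell^2$. Finally,
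\[
\sum_{|x_j|>y}r_j-\Re\mathfrak m=\frac1y\sum_jh(x_j/y),\qquad h(u)=\frac{\mathbf 1_{|u|>1}}u-\frac u{1+u^2}.
\]
The function $h$ is odd and $O(|u|^{-3})$. As $N\to\infty$, the right side converges to the same sum for the sine process. That sum tends to zero as $y\to\infty$, by ergodicity. Together with \eqref{far} and $\Re m(E)=-E/2$, this identifies the limit of $b$.
\end{proof}

\subsection{Chaos expansion of the characteristic polynomial}
The law of $\sV$ is invariant under conjugation by the eigenvector matrix of $\sH$. So we may take $\sH$ diagonal and regard $\sV$ as a minor of a fixed array indexed by $\mathbb Z$.

For a finite $I\subset\mathbb Z$, expand $\det\sV_I$ over permutations. Replace the factor $|\sV_{jl}|^2$ coming from each transposition by $|\sV_{jl}|^2-1$, and call the result $\mathsf D_I$. Each term is a product of centered functions of distinct entries, and the indices of these entries cover exactly $I$. So the $\mathsf D_I$ are orthogonal. A term can be correlated only with those obtained by reversing some of its cycles, which gives
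\[
\E|\mathsf D_I|^2\le2^{|I|}|I|! .
\]
Let $\gamma$ be a standard real Gaussian variable. Undoing the centering produces signed perfect matchings, so
\[
\det\sV_J=\sum_{I\subset J}\mathsf D_I\,\E(\ii\gamma)^{|J\setminus I|}.
\]
It follows that $\det(\sH+\theta\sV-w)/\det\sH=\zeta_{r,b}(\theta,w)$, where
\begin{equation}\label{zeta}
\begin{aligned}
\zeta_{r,b}(\theta,w)&=\sum_I\theta^{|I|}\,\mathsf D_I\prod_{j\in I}r_j\;\E_\gamma\,\Xi_I(w-\ii\theta\gamma),\\
\Xi_I(w)&=e^{-bw}\prod_{j\in I}e^{wr_j}\prod_{j\notin I}(1-wr_j)e^{wr_j}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:zeta}
For all real $(r,b)\in\ell^2\times\R$, the series \eqref{zeta} defines a random entire function on $\mathbb C^2$. It depends continuously on $(r,b)$ in $L^2$, locally uniformly in $(\theta,w)$. For each fixed real $\theta$, almost surely $\zeta_{r,b}(\theta,\cdot)\not\equiv0$.
\end{lemma}
\begin{proof}
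Let $(r,b)$ range over a compact set and $(\theta,w)$ over a bounded set. For every $\delta>0$ there is a finite set of indices outside which $\sum r_j^2\le\delta$. We use
\[
|(1-u)e^u|\le e^{|u|^2/2},\qquad \sum_{j\in I}|r_j|\le\sqrt{|I|}\,\|r\|_2 .
\]
These give $|\Xi_I(w')|\le C_\delta^{1+|I|}e^{\delta|w'|^2}$ for all $w'\in\mathbb C$. Hence $|\E_\gamma\Xi_I(w-\ii\theta\gamma)|\le C^{1+|I|}$. The same splitting of indices gives, for every $\delta>0$,
\[
k!\sum_{|I|=k}\prod_{j\in I}r_j^2\le C_\delta\,\delta^k .
\]
By orthogonality, the series converges uniformly in $L^2$. Each part with $|I|=k$ is continuous in $(r,b)$, by dominated convergence. The mean value inequality upgrades these statements to locally uniform ones.

Now fix a real $\theta$. By continuity, $\zeta_{r,b}$ is the almost sure limit of a sequence $\zeta_N$ of normalized finite determinants. Their zeros in $w$ are real. By Hurwitz's theorem, $\zeta_{r,b}(\theta,\cdot)\equiv0$ exactly when $\zeta_N(\theta,\ii)\to0$. Resolvents at $\ii$ have norm at most one. So changing finitely many entries of $\sV$ changes $|\zeta_N(\theta,\ii)|$ by a factor that is bounded above and below uniformly in $N$. The event therefore has probability zero or one.

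If it had probability one, then $\E\zeta_{r,b}(\theta,w)=\E_\gamma\Xi_\emptyset(w-\ii\theta\gamma)$ would vanish for all $w$. Average this over $w=\theta\gamma'$, with $\gamma'$ an independent copy of $\gamma$. The mean value property gives $\Xi_\emptyset(0)=0$, whereas $\Xi_\emptyset(0)=1$.
\end{proof}

By Lemmas \ref{lem:zero} and \ref{lem:zeta}, along any subsequence we may pass to a further one and to a coupling in which the characteristic polynomials converge almost surely, locally uniformly on $\mathbb C^2$.

Fix a real $\theta$. The zeros are real and the limit is not identically zero. So on bounded sets the polynomials are bounded below by $c|\Im w|^k$, for some random finite $k$. By Cauchy's estimates, $\partial_\theta^\ell\partial_w\log\zeta$ is bounded by a fixed power of $|\Im w|^{-1}$. The Helffer--Sj\"ostrand formula and dominated convergence then give the convergence of every statistic.

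It remains to remove the dependence on $E$. Let $b_0=-E/2$. A complex shift of $\gamma$ in \eqref{zeta} gives
\[
\zeta_{r,b}(\theta,w)=e^{-b_0w-b_0^2\theta^2/2}\,\zeta_{r,b-b_0}(\theta,w+b_0\theta^2).
\]
So the limiting eigenvalues of $\sH_\sV(\theta)=\sH+\theta\sV+b_0\theta^2$ are the zeros of $\zeta_{r,b-b_0}(\theta,\cdot)$, where $b-b_0=\mathrm{p.v.}\sum r_j$. Finally,
\[
\zeta_{r/\rho,\,b/\rho}(\rho\theta,\rho w)=\zeta_{r,b}(\theta,w),
\]
and this rescaling turns $(x_j)$ into the sine process of unit density. \qed

\section{Proof of Theorem \ref{thm:2}}\label{sec:thouless}

The numbers $\epsilon_j$, $v_j$ and $2\pi\kappa_j$ are the value and the first two derivatives at $\sigma=0$ of an eigenvalue of $\mathcal H(\sigma)$. Suppose that $\psi(u)=u$ near one eigenvalue, and that the support of $\psi$ contains no other. Then these three numbers are $\partial_\sigma^\ell\Tr\psi(\mathcal H(\sigma))$ for $\ell=0,1,2$. The sine process is simple. So a fine partition of a bounded window puts us in this situation for all its levels, with probability close to one.

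By Proposition \ref{prop:comp}, the point process $\{(\epsilon_j,v_j,\kappa_j)\}$ thus has the same limit as the one built from $\rho\,\sH_\sV(\sigma/\rho)$. For that family, perturbation theory gives $v_j=\sV_{jj}$ and
\begin{equation}\label{h}
h_j\coloneqq\sum_{l\ne j}\frac{|\sV_{jl}|^2}{x_l-x_j}=-\frac E2-\kappa_j\,\Im m(E).
\end{equation}
By Lemma \ref{lem:zero}, in the limit
\[
\pi\kappa_j=\mathrm{p.v.}\sum_{l\ne j}\frac{|\sV_{jl}|^2}{\epsilon_j-\epsilon_l},
\]
where $(\epsilon_j)$ is the sine process of unit density. This marked process is stationary. Its intensity is therefore the product of Lebesgue measure, the law of $\sV_{00}$, and a probability measure $\mu$. The measure $\mu$ has no atoms and does not depend on $E$. Expectations converge, by the moment bound in Lemma \ref{lem:zero}.

It remains to show that $\mu=\mu_\beta$. This is the mean-field formula of \cite{vO,FS}, and we include a proof. We may replace $H$ by $M$ and choose $E$ freely. Write $m=m(E)$, and let $\mu^E$ be the image of $\mu$ under $\kappa\mapsto-E/2-\kappa\Im m$.

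Let $Y_N=\sqrt NM$, and let $\mathbf v$ be an independent standard Gaussian vector, real for $\beta=1$ and complex for $\beta=2$. Put $h_N(\lambda)=N^{-1/2}\mathbf v^*(Y_N-\lambda)^{-1}\mathbf v$. By the joint eigenvalue density, the pairs $(\lambda,h)$ formed by an eigenvalue of $Y_{N+1}$ and its sum \eqref{h} have intensity
\[
c_N\,e^{-\beta\lambda^2/4}\,\E\big[|\det(Y_N-\lambda)|^\beta;\ h_N(\lambda)\in\dd h\big]\,\dd\lambda ,
\]
up to a factor $1+o(1)$ in $h$. We have just shown that in a microscopic window around $\lambda=E\sqrt N$ this converges to Lebesgue measure times $\mu^E$.

Now regard $\mathbf v$ as the last column of $Y_{N+1}$. The Schur complement formula gives
\[
\det(Y_{N+1}-\lambda)=\sqrt N\,\big(-E-h_N(\lambda)+o(1)\big)\det(Y_N-\lambda).
\]
By rotation invariance, $h_{N+1}(\lambda)$ may be replaced, jointly with this determinant, by $(1+o(1))\sqrt N$ times the last diagonal entry of $(Y_{N+1}-\lambda)^{-1}$. That is, it may be replaced by $(1+o(1))/(-E-h_N(\lambda)+o(1))$. The $o(1)$ terms involve only a diagonal entry and the length of a new Gaussian vector, which are independent of $(Y_N,\mathbf v)$.

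Let $\mathsf T(h)=-1/(E+h)$. Comparing the intensities for $N$ and $N+1$, we find a constant $c\in(0,\infty)$ such that
\[
\int\varphi\,\dd\mu^E=c\int|E+h|^\beta\varphi(\mathsf Th)\,\mu^E(\dd h),\qquad\varphi\in C_c(\R\setminus\{0\}).
\]
We have $\mathsf Tm=m$ and $|\mathsf Th-m|=|h-m|/|E+h|$. So the measure $\tilde\mu=|h-m|^\beta\mu^E$ satisfies $\tilde\mu=c\,\mathsf T_*\tilde\mu$. It is finite, because a neighbourhood of infinity is the image under $\mathsf T$ of a bounded set. Hence $c=1$.

The map $\mathsf T$ is conjugate to a rotation of the circle through the angle $2\arg m$. Choose $E$ so that this rotation is irrational. Its invariant measure is then unique up to a constant, and equals $|h-m|^{-2}\dd h$. Thus $\mu^E$ is proportional to $|h-m|^{-2-\beta}\dd h$, which means that $\mu=\mu_\beta$. \qed

\begin{thebibliography}{99}\footnotesize\setlength{\itemsep}{0pt}
\bibitem{AALR} E. Abrahams, P. W. Anderson, D. C. Licciardello, T. V. Ramakrishnan. Scaling theory of localization: absence of quantum diffusion in two dimensions. \emph{Phys. Rev. Lett.} 42, 1979.
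\bibitem{AM} E. Akkermans, G. Montambaux. Conductance and statistical properties of metallic spectra. \emph{Phys. Rev. Lett.} 68, 1992.
\bibitem{AIE} A. Altland, S. Iida, K. B. Efetov. The crossover between orthogonal and unitary symmetry in small disordered systems: a supersymmetry approach. \emph{J. Phys. A} 26, 1993.
\bibitem{BGM} E. Bacry, S. Ga\"iffas, J.-F. Muzy. Concentration inequalities for matrix martingales in continuous time. \emph{Probab. Theory Related Fields} 170, 2018.
\bibitem{BDH} A. Black, R. Drogin, F. Hern\'andez. Tail bounds for the Dyson series of random Schr\"odinger equations. arXiv:2502.02566.
\bibitem{BMP} P. Bourgade, K. Mody, M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} 390, 2022.
\bibitem{BHMM} D. Braun, E. Hofstetter, A. MacKinnon, G. Montambaux. Level curvatures and conductances: a numerical study of the Thouless relation. \emph{Phys. Rev. B} 55, 1997.
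\bibitem{BJLP} L. Bruneau, V. Jak\v si\'c, Y. Last, C.-A. Pillet. Landauer--B\"uttiker and Thouless conductance. \emph{Comm. Math. Phys.} 338, 2015.
\bibitem{CGIMZ} G. Casati, I. Guarneri, F. M. Izrailev, L. Molinari, K. \.Zyczkowski. Periodic band random matrices, curvature, and conductance in disordered media. \emph{Phys. Rev. Lett.} 72, 1994.
\bibitem{CNN} R. Chhaibi, J. Najnudel, A. Nikeghbali. The circular unitary ensemble and the Riemann zeta function: the microscopic landscape and a new approach to ratios. \emph{Invent. Math.} 207, 2017.
\bibitem{CES} G. Cipolloni, L. Erd\H os, D. Schr\"oder. Quenched universality for deformed Wigner matrices. \emph{Probab. Theory Related Fields} 185, 2023.
\bibitem{DYYY3} S. Dubova, F. Yang, H.-T. Yau, J. Yin. Delocalization of non-mean-field random matrices in dimensions $d\ge3$. arXiv:2507.20274.
\bibitem{DY} S. Dubova, K. Yang. Quantum diffusion and delocalization in one-dimensional band matrices via the flow method. Preprint, 2024.
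\bibitem{DYYY2} S. Dubova, K. Yang, H.-T. Yau, J. Yin. Delocalization of two-dimensional random band matrices. arXiv:2503.07606.
\bibitem{DM} N. Dupuis, G. Montambaux. Aharonov--Bohm flux and statistics of energy levels in metals. \emph{Phys. Rev. B} 43, 1991.
\bibitem{ET} J. T. Edwards, D. J. Thouless. Numerical studies of localization in disordered systems. \emph{J. Phys. C} 5, 1972.
\bibitem{EL} L. Erd\H os, J. Lee. Mesoscopic eigenvalue statistics for correlated random matrices. arXiv:2607.05848.
\bibitem{ER} L. Erd\H os, V. Riabov. The zigzag strategy for random band matrices. arXiv:2506.06441.
\bibitem{FZ} J. Fan, G. Zou. Poisson statistics of one-dimensional random band matrices. arXiv:2609.23389.
\bibitem{FS} Y. V. Fyodorov, H.-J. Sommers. Universality of ``level curvature'' distribution for large random matrices: systematic analytical approaches. \emph{Z. Phys. B} 99, 1995.
\bibitem{GR} P. Ghosal, G. Remy. Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices. arXiv:2611.15085.
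\bibitem{LSY} B. Landon, P. Sosoe, H.-T. Yau. Fixed energy universality of Dyson Brownian motion. \emph{Adv. Math.} 346, 2019.
\bibitem{vO} F. von Oppen. Exact distribution of eigenvalue curvatures of chaotic quantum systems. \emph{Phys. Rev. Lett.} 73, 1994; and \emph{Phys. Rev. E} 51, 1995, for the time-reversal invariant case.
\bibitem{PM} A. Pandey, M. L. Mehta. Gaussian ensembles of random Hermitian matrices intermediate between orthogonal and unitary ones. \emph{Comm. Math. Phys.} 87, 1983.
\bibitem{SA} B. D. Simons, B. L. Altshuler. Universalities in the spectra of disordered and chaotic systems. \emph{Phys. Rev. B} 48, 1993.
\bibitem{vSW} P. von Soosten, S. Warzel. Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} 24, 2019.
\bibitem{VV} B. Valk\'o, B. Vir\'ag. The many faces of the stochastic zeta function. \emph{Geom. Funct. Anal.} 32, 2022.
\bibitem{YY} H.-T. Yau, J. Yin. Delocalization of one-dimensional random band matrices. arXiv:2501.01718.
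\bibitem{ZD} J. Zakrzewski, D. Delande. Parametric motion of energy levels in quantum chaotic systems. I. Curvature distributions. \emph{Phys. Rev. E} 47, 1993.
\end{thebibliography}

\end{document}
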